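\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}

\title[Heat equations with H\"older drift and degenerate noise]{Uniqueness and non-uniqueness for stochastic heat equations with H\"older drift and degenerate noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider non-negative solutions of $\partial_tu=\frac12\partial_x^2u+b(u)+u^\beta\dot W$, where $\dot W$ is space-time white noise and $\beta\in[1/2,1)$. Uniqueness in law holds for every uniformly continuous drift with $b(0)\geq0$ that is H\"older at zero with a positive exponent $\eta>4\beta-3$. Uniqueness is pathwise if $\beta>3/4$. In particular, super-Brownian motion is well posed with H\"older drifts of any exponent. The value $4\beta-3$ is sharp: for $b(u)=\theta u^\eta$ and smaller $\eta$, a solution leaves zero. At $\eta=4\beta-3$ the equation is self-similar and has a phase transition in $\theta$, which we characterize by a Cram\'er-type condition. Above the transition, uniqueness survives in a class of solutions spending no time at zero.
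\end{abstract}
\maketitle

\section{Introduction and Results}

A drift that is not Lipschitz at an equilibrium may allow solutions to leave it. A noise that vanishes at the same point may or may not prevent this. Berestycki, D\"oring, Mytnik and Zambotti \cite{BDMZ} decided the question for the self-similar equation
\begin{equation}\label{sde}
dZ_t=Z_{t-}^\beta\,dL_t+\theta Z_t^\eta\,dt,\qquad \eta=1-\alpha(1-\beta)>0,
\end{equation}
with $L$ spectrally positive and $\alpha$-stable. They showed that a solution spending no time at zero exists precisely when $\theta>\Gamma(\alpha\beta)/\Gamma(\eta)$, and that it is then unique.

Here we solve the corresponding problem for the stochastic heat equation
\begin{equation}\label{spde}
\partial_tu=\tfrac12\partial_x^2u+b(u)+u^\beta\dot W,\qquad u\geq0,\quad t\geq0,\ x\in\R,
\end{equation}
where $\dot W$ is Gaussian space-time white noise and $\beta\in[1/2,1)$. The two tools of \cite{BDMZ}, Lamperti's time change and It\^o's formula for a power of the solution, are both unavailable in this setting. The following is known.
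\begin{itemize}
\item[-] For Lipschitz $b$ and $\beta>3/4$, pathwise uniqueness is due to Mytnik and Perkins \cite{MP}. See \cite{LXY} for the exponent $3/4$. For $b=0$, uniqueness in law is classical at $\beta=1/2$ (super-Brownian motion) and is due to Mytnik \cite{M} for $\beta>1/2$. Pathwise uniqueness fails for $b=0$ and $\beta=1/2$, by Li and Sun \cite{LS}.
\item[-] Additive noise regularizes very irregular drifts \cite{GP}. For degenerate noise, Girsanov's theorem treats drifts dominated by the noise coefficient, as in \cite{MMR}. In \eqref{spde} this means $|b(z)|\leq Cz^\beta$.
\item[-] Beyond that range, the results we know of concern square-root noise and drifts having a series or Laplace representation suited to duality. They are due to Barnes, Mytnik and Sun \cite{BMS} for Wright--Fisher noise and to Mytnik and Weinberger \cite{MW,MW2} for super-Brownian motion. These works also cover some discontinuous drifts, which we do not consider.
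\end{itemize}

We work on a stochastic basis with filtration $(\cF_t)$ satisfying the usual conditions. Let $C_{\rm tem}$ be the space of continuous $f$ with $\sup_x|f(x)|e^{-\lambda|x|}<\infty$ for all $\lambda>0$. A {\it solution} is a non-negative adapted process $u_t=u(t,\cdot)$, continuous in $C_{\rm tem}$, that satisfies \eqref{spde} against test functions in $C_c^\infty(\R)$. It is {\it strong} if it is adapted to the augmented filtration of $W$. In all three theorems the initial condition $u_0$ is an arbitrary non-negative, bounded, uniformly continuous function.

\begin{theorem}\label{T1}
Let $\beta\in[1/2,1)$ and let $b:[0,\infty)\to\R$ be uniformly continuous with $b(0)\geq0$. Suppose that $|b(z)-b(0)|\leq Cz^\eta$ on $[0,1]$ for some
\[
\eta>\max(0,4\beta-3).
\]
Then \eqref{spde} has a weak solution, and it is unique in law. If $\beta>3/4$, the solution is pathwise unique and strong.
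\end{theorem}

For $\beta\leq3/4$, and in particular for super-Brownian motion, every H\"older exponent is therefore allowed, and $b$ needs no special form. For larger $\beta$ the restriction is necessary, as is seen from
\begin{equation}\label{power}
\partial_tu=\tfrac12\partial_x^2u+\theta u^\eta+u^\beta\dot W,\qquad \theta>0,\ \eta\in(0,1).
\end{equation}
If $u$ solves \eqref{power}, then $\ell^{-1}u(r^2t,rx)$ solves the same equation with the drift and the noise multiplied, respectively, by
\begin{equation}\label{scaling}
r^2\ell^{\eta-1}\qquad\text{and}\qquad r^{1/2}\ell^{\beta-1}.
\end{equation}
So \eqref{power} is self-similar exactly when $\eta=4\beta-3$. In analogy with \cite{BDMZ}, we introduce the class
\[
\cS:=\Big\{u\ \Big|\ \lim_{\eps\downarrow0}\ \sup_{x\in\R}\P(u(t,x)\leq\eps)=0\ \text{ for a.e. }t>0\Big\}.
\]
Its members spend no time at zero, uniformly in space. A spatially stationary solution belongs to $\cS$ if and only if its zero set is almost surely Lebesgue-null.

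\begin{theorem}\label{T2}
Let $\beta\in(3/4,1)$, $0<\eta<4\beta-3$ and $\theta>0$. Among the solutions of \eqref{power} with $\inf\{t:u_t\not\equiv0\}=0$ a.s., there is exactly one for each $u_0$ and given noise. It is strong, belongs to $\cS$, and is almost surely strictly positive on $(0,\infty)\times\R$. Thus pathwise uniqueness holds if $u_0\not\equiv0$, and uniqueness in law fails if $u_0\equiv0$.
\end{theorem}

\begin{theorem}\label{T3}
Let $\beta\in(3/4,1)$ and $\eta=4\beta-3$. There is $\theta_c=\theta_c(\beta)\in(0,\infty)$ with the following properties.
\begin{itemize}
\item[A)] If $\theta>\theta_c$, then for every $u_0$ equation \eqref{power} has a pathwise unique solution in $\cS$, and it is strong. For $u_0\equiv0$ this solution is self-similar, and uniqueness in law among all solutions fails.
\item[B)] If $\theta\leq\theta_c$, then for every $u_0$ equation \eqref{power} has a strong solution that is pathwise unique among all solutions. In particular, no solution leaves zero.
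\end{itemize}
Moreover, let $\underline u$ be the minimal solution with $u_0\equiv1$. Then $\theta>\theta_c$ if and only if
\begin{equation}\label{cramer}
\E\big[\underline u(T,0)^{1-\eta}\big]>1\quad\text{for some }T>0.
\end{equation}
\end{theorem}

\begin{remark}
For the absorbed solution of \eqref{sde}, the power $Z^{1-\eta}$ has the constant drift $(1-\eta)(\theta-\Gamma(\alpha\beta)/\Gamma(\eta))$ until absorption. Hence \eqref{cramer} is a spatial form of the criterion in \cite{BDMZ}, which in turn is the Cram\'er condition of Fitzsimmons \cite{F} and Rivero \cite{R}. We do not know a closed formula for $\theta_c$.
\end{remark}

Together, the theorems decide for all parameters whether \eqref{power} is well posed in law for every $u_0$:
\begin{itemize}
\item[-] it is if $\eta>4\beta-3$, whatever the value of $\theta$;
\item[-] it is not if $\eta<4\beta-3$, whatever the value of $\theta$;
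\item[-] if $\eta=4\beta-3$, it is precisely when $\theta\leq\theta_c$.
\end{itemize}

\subsubsection*{Organization of the Proofs}
Section 2 prepares comparison and duality. Section 3 contains the main estimate, Lemma \ref{key}, and combines it with a coupling to prove Theorem \ref{T1}. Section 4 proves uniqueness in $\cS$ and Theorem \ref{T2}. Section 5 treats the self-similar case.

\section{Comparison and Duality}

We write $P_t$ and $p_t$ for the heat semigroup and kernel, and $\la f,g\ra=\int fg\,dx$. In the proofs the drift may also depend on $x$, and the initial condition may be random. We call an initial condition {\it admissible} if it is $\cF_0$-measurable, non-negative and in $C_{\rm tem}$, if each of its moments is bounded in $x$, and if $\sup_x\E|u_0(x+h)-u_0(x)|\to0$ as $h\to0$.

We use the following standard facts; see \cite{Sh,MP}. Consider an equation or system with continuous coefficients of linear growth and admissible initial data. The mild form and the Burkholder and Gronwall inequalities give, for $p\geq2$, $s,t\leq T$ and $\hat u_t=u_t-P_tu_0$,
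\begin{equation}\label{mom}
\E|u(t,x)|^p\leq C,\qquad \E|\hat u(t,x)-\hat u(s,y)|^p\leq C\big(|t-s|^{p/4}+|x-y|^{p/2}\big).
\end{equation}
Here $C$ depends only on $p$, $T$, the growth constant and the moments of $u_0$. Thus $u_t$ is admissible, uniformly in $t\leq T$. We may therefore restart a solution at a fixed time $t$, also after a change of measure with a bounded $\cF_t$-measurable density.

Suppose further that the initial conditions converge, with uniformly bounded moments, and that the coefficients converge locally uniformly, with a common growth constant. Then the solutions are tight, and every limit point solves the limiting equation.

\begin{lemma}\label{ext}
Let $(v,W)$ solve \eqref{spde} with a continuous drift of linear growth, and let $v_0,w_0$ be admissible. Let $f(x,v,w)$, $A_1(v,w)$, $A_2(v,w)$ be continuous and bounded by $C(1+v+w)$ for $v,w\geq0$, with $f(x,v,0)\geq0$ and $A_i(v,0)=0$. Then some stochastic basis carries a copy of $(v,w_0,W)$, a second independent white noise $W'$, and a non-negative solution, started from $w_0$, of
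\[
\partial_tw=\tfrac12\partial_x^2w+f(x,v,w)+A_1(v,w)\dot W+A_2(v,w)\dot W'.
\]
\end{lemma}

\begin{proof}
Interpolate the coefficients linearly in $w$ on the mesh $1/k$, multiply them by a smooth cutoff in $(x,v,w)$, and extend them constantly to $w<0$. The new coefficients are bounded, Lipschitz in $w$, and have the same signs at $w=0$. The corresponding equation has a unique solution $w^k$. It is non-negative by the comparison theorem for predictable Lipschitz coefficients \cite[Section 2]{Sh}; the two noise terms can be written as $w^k$ times a bounded predictable factor times a single white noise. By \eqref{mom} the sequence $(v,w^k,W,W')$ is tight, and any limit point has the required properties.
\end{proof}

Taking $v\equiv0$ gives weak existence for \eqref{spde} whenever $b$ is continuous, of linear growth and $b(0)\geq0$.

The theorem of Mytnik and Perkins \cite[Theorem 1.2]{MP} states that pathwise uniqueness holds among real-valued solutions in $C(\R_+,C_{\rm tem})$ if the drift is Lipschitz and the noise coefficient has linear growth and is H\"older of order greater than $3/4$. By the Yamada--Watanabe argument, the solution is then a measurable function of the initial condition and the noise.

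\begin{cor}\label{comp}
Let $\beta>3/4$. Let $b^1\leq b^2$ be continuous drifts of linear growth with $b^1(0)\geq0$, at least one of them Lipschitz. If $u^1,u^2$ are corresponding solutions with the same noise and admissible $u_0^1\leq u_0^2$, then $u^1\leq u^2$ a.s.
\end{cor}

\begin{proof}
Suppose $b^2$ is Lipschitz, so that $u^2=F(u_0^2,W)$. Apply Lemma \ref{ext} with $v=u^1$, $w_0=u_0^2-u_0^1$, and
\[
f=b^2(v+w)-b^1(v),\qquad A_1=(v+w)^\beta-v^\beta,\qquad A_2=0.
\]
Then $v+w$ solves the equation with drift $b^2$. Hence $F(v_0+w_0,W)=v+w\geq v$, and this inequality depends only on the law of $(v,w_0,W)$. If $b^1$ is Lipschitz, take $v=u^2$ and argue in the same way with $v-w$, using the coefficients $b^1(z^+)$ and $(z^+)^\beta$.
\end{proof}

We next set up a duality. It combines the approximating dual of Mytnik \cite{M} for the noise with additional branching for the drift, an idea used in \cite{AT,BMS,MW}. Consider a reference drift
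\begin{equation}\label{B}
B(x,z)=a(x)+\kappa z+\int_0^\infty(1-e^{-\lambda z})\,\mu(d\lambda),
\end{equation}
where $a\geq0$ is bounded and continuous, $\kappa\geq0$, and $L:=\kappa+\int\lambda\,\mu(d\lambda)<\infty$. For $\beta>1/2$, let $\pi$ be the $2\beta$-stable L\'evy measure with
\[
\tfrac12z^{2\beta}=\int_0^\infty(e^{-\lambda z}-1+\lambda z)\,\pi(d\lambda),
\]
and put $c_k=\int_{1/k}^\infty\lambda\,\pi(d\lambda)$. For $\beta=1/2$, put $\pi=0$ and $c_k=1/2$.

Given $0\leq\phi\in C_c^\infty(\R)$ and $\eps_k>0$, define a Markov process $Y=Y^k$ as follows. It starts from $\phi$, follows the equation
\[
\partial_sY=\tfrac12\partial_x^2Y+\kappa Y-c_kY^2
\]
between jumps, and jumps by $\lambda p_{\eps_k}(\cdot-x)$ at rate
\[
\mathbf 1_{\{\lambda>1/k\}}\big(Y(x)^2\pi(d\lambda)+Y(x)\mu(d\lambda)\big)\,dx.
\]
Its values are non-negative smooth functions that decay, with their derivatives, faster than any exponential. Note that $Y$ does not depend on $a$. Set
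\[
m_s=\la Y_s,1\ra,\qquad \cE_s=\exp\Big(-\int_0^s\la a,Y_r\ra\,dr\Big).
\]

\begin{lemma}\label{dual}
The process $Y$ does not explode, and $e^{-Ls}m_s$ is a supermartingale. Let $u$ be a solution independent of $Y$, with a continuous drift $b$ of linear growth and admissible $u_0$. If $\eps_k\to0$ fast enough, there are stopping times $\tau_k$ of $Y$ such that, uniformly in $t\leq T$ as $k\to\infty$,
\begin{align*}
\E e^{-\la u_t,\phi\ra}&=\E\big[\cE_te^{-\la u_0,Y_t\ra}\big]\\
&\quad+\E\int_0^{t\wedge\tau_k}\cE_se^{-\la u_{t-s},Y_s\ra}\la B(u_{t-s})-b(u_{t-s}),Y_s\ra\,ds+o(1).
\end{align*}
The same sequence $\eps_k$ can be used for finitely many solutions.
\end{lemma}

\begin{proof}
The drift of $m_s$ is at most $Lm_s$. The drift of $e^{-m_s}$ is at least
\[
e^{-m_s}\big(c\la Y_s^2,1\ra-Lm_s\big),
\]
where $c=\int_1^\infty(e^{-\lambda}-1+\lambda)\pi(d\lambda)$ if $\beta>1/2$ and $c=1/2$ otherwise. So, up to any given jump, $e^{-Ls}m_s$ is a supermartingale and
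\[
c\,\E\int_0^Te^{-m_s}\la Y_s^2,1\ra\,ds\leq1+LT.
\]
It follows that the clock $\int_0^T\la Y_s+Y_s^2,1\ra\,ds$ is tight, uniformly in $k$ and in the number of jumps. For fixed $k$ the jump rate is bounded by a multiple of the rate of this clock, so $Y$ does not explode.

Let $G(s,y)=\E e^{-\la u_{t-s},y\ra}$, and abbreviate $u=u_{t-s}$ and $u'=P_{\eps_k}u_{t-s}$. It\^o's formula gives
\[
\partial_sG(s,y)=\E\Big[e^{-\la u,y\ra}\big(\tfrac12\la u,\partial_x^2y\ra+\la b(u),y\ra-\tfrac12\la u^{2\beta},y^2\ra\big)\Big].
\]
A jump of $Y$ multiplies $e^{-\la u,Y\ra}$ by $e^{-\lambda u'(x)}$. Adding the contributions of the flow, the jumps and $\cE$, we find that $\cE_sG(s,Y_s)$ has drift
\[
\cE_s\,\E^u\Big[e^{-\la u,Y_s\ra}\big(\la b(u)-B(u)+R_1,Y_s\ra+\la R_2,Y_s^2\ra\big)\Big].
\]
Here $\E^u$ integrates over $u$ only, and
\begin{align*}
R_1&=\int_0^\infty(1-e^{-\lambda u})\mu(d\lambda)-\int_{1/k}^\infty(1-e^{-\lambda u'})\mu(d\lambda),\\
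R_2&=c_ku+\int_{1/k}^\infty(e^{-\lambda u'}-1)\pi(d\lambda)-\tfrac12u^{2\beta}.
\end{align*}
These remainders satisfy
\[
|R_1|+|R_2|\leq(L+c_k)|u-u'|+u\int_0^{1/k}\lambda\,\mu(d\lambda)+u^2\int_0^{1/k}\lambda^2\pi(d\lambda).
\]
By admissibility, if $\eps_k\to0$ fast enough, the expectation of the right-hand side is bounded on $[0,T]\times\R$ by some positive $\rho_k\to0$. Stop at the time $\tau_k$ when the clock reaches $\rho_k^{-1/2}$. The remainders then contribute at most $\rho_k^{1/2}$. Since $\P(\tau_k\leq T)\to0$ and $0\leq\cE G\leq1$, the formula follows.
\end{proof}

\begin{cor}\label{law}
Uniqueness in law holds for \eqref{spde} with the drift \eqref{B}.
\end{cor}

\begin{proof}
By Lemma \ref{dual} with $b=B$, the law of an admissible $u_0$ determines the law of each $u_t$. Admissibility is preserved by restarting and by bounded changes of measure. So the usual induction on the number of times applies, as in \cite[Theorem 4.4.2]{EK}.
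\end{proof}

\section{Local Masses and the Proof of Theorem \ref{T1}}

A non-negative semimartingale that receives little drift has little quadratic variation. Krylov \cite{K} applied this principle to local masses of an SPDE to prove compact support. We apply it on all parabolic boxes at once, and at every scale.

\begin{lemma}\label{weak}
Let $M$ be a continuous local martingale and $A$ a continuous adapted increasing process on $[0,T]$, both started at zero, with $M+A\geq0$. Then for $y>0$,
\[
\P\big(\la M\ra_T\geq y^2\big)\leq7\,\E[1\wedge(A_T/y)].
\]
\end{lemma}

\begin{proof}
We may take $y=1$. Let $\tau$ be the first time $A$ reaches $1$, or $T$ if it does not. Up to $\tau$, the local martingale $e^{-M-\la M\ra/2}$ is bounded by $e$. Therefore
\[
1\leq\E e^{A_\tau-\la M\ra_\tau/2}\leq2\E A_\tau+\E e^{-\la M\ra_\tau/2}.
\]
This gives $\P(\la M\ra_\tau\geq1)\leq6\,\E A_\tau$. It remains to add $\P(A_T\geq1)$.
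\end{proof}

\begin{lemma}\label{key}
Let $\beta\in[1/2,1)$, $0<\eta<\beta$ and $\eta\geq4\beta-3$. There is $\theta_*>0$, infinite if $\eta>4\beta-3$, with the following property. Let $w\geq0$ solve
\[
\partial_tw=\tfrac12\partial_x^2w+g+D^\beta\dot W,\qquad w_0=0.
\]
Suppose that $w,g,D$ and $J\geq0$ are predictable fields with bounded second moments on $[0,T]\times\R$, and that
\[
D\geq w,\qquad g\leq\theta D^\eta+\kappa w+J
\]
for constants $0\leq\theta<\theta_*$ and $\kappa\geq0$. Put $\bar J=\E\int_0^T\!\int Je^{-|x|}dx\,dt$. Then
\[
\sup_{t\leq T}\ \E\int w(t,x)e^{-|x|}dx\leq C\big(\bar J+\bar J^{\eta/2}\big),
\]
where $C$ depends only on $\beta,\eta,\theta,\kappa,T$.
\end{lemma}

\begin{proof}
Extend all fields by zero to negative times, and write $(f)_Q$ for the average of $f$ over $Q$.

\textbf{Step 1: One box.} For $s\leq T$ let
\[
Q=(s-r^2,s]\times[y,y+r),\qquad Q^*=(s-2r^2,s]\times[y-r,y+2r).
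\]
Choose a smooth $\psi$ with values in $[0,1]$ that equals $1$ on $Q$, vanishes near the bottom and the sides of $Q^*$, and satisfies $|\partial_t\psi|+|\partial_x^2\psi|\leq Cr^{-2}$. The process $\la w_t,\psi_t\ra$ is non-negative and starts from zero. The increasing part of its drift is at most
\[
\int_{Q^*}(Cr^{-2}w+g^+)\leq Cr\,(w+r^2g^+)_{Q^*}.
\]
Since $2\beta\geq1$, its quadratic variation is at least $\int_QD^{2\beta}\geq r^3(D)_Q^{2\beta}$. For $\ell>0$ and $z\in(0,1)$, Lemma \ref{weak} therefore gives
\[
\P\big((D)_Q\geq z\ell\big)\leq Cz^{-\beta}\,\E\Big[1\wedge\frac{(w+r^2g^+)_{Q^*}}{r^{1/2}\ell^\beta}\Big].
\]
As $\beta<1$, we can integrate over $z$ and obtain
\begin{equation}\label{box}
\E\Big[1\wedge\frac{(D)_Q}{\ell}\Big]\leq C\,\E\Big[1\wedge\frac{(w+r^2g^+)_{Q^*}}{r^{1/2}\ell^\beta}\Big].
\end{equation}

\textbf{Step 2: The scales.} Let $\Lambda>1$ be such that $\Lambda^{2(1-\beta)}$ is an integer, and let $\ell_0>0$. Put
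\[
\ell_j=\ell_0\Lambda^{-j},\qquad r_j=\Lambda^2\ell_j^{2(1-\beta)},\qquad\vartheta=\theta\Lambda^4\ell_0^{\eta-(4\beta-3)}.
\]
Then, for $j\geq0$,
\begin{equation}\label{rel}
r_j^{1/2}\ell_j^\beta=\ell_{j-1},\qquad \theta r_j^2\leq\vartheta\,\ell_j^{1-\eta}.
\end{equation}
We always take $\ell_0$ so small that $r_0\leq1$ and $\kappa r_0^2\leq1$. Below we fix $\Lambda$ and then require $\vartheta$ to be smaller than a constant depending on $\beta,\eta$. If $\eta>4\beta-3$, this is achieved by decreasing $\ell_0$. If $\eta=4\beta-3$, this requirement defines $\theta_*$.

Fix $t\leq T$. For $j\geq0$, tile $(-\infty,t]\times\R$ by boxes of size $r_j^2\times r_j$ with a corner at $(t,0)$. These tilings are nested. Let $\Pi_j$ denote averaging over the boxes of the $j$-th tiling. Put $\omega(x)=e^{-|l|r_0}$ on $[lr_0,(l+1)r_0)$, $l\in\mathbb Z$, and for $f\geq0$ write
\[
\|f\|=\E\int_{-\infty}^t\int f\omega\,dx\,ds.
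\]
The weight $\omega$ is comparable to $e^{-|x|}$ and constant on each box. Jensen's inequality gives
\begin{equation}\label{jensen}
\|1\wedge f\|\leq\|1\wedge\Pi_{j+1}f\|\leq\|1\wedge\Pi_jf\|.
\end{equation}
Each $Q^*$ consists of six boxes with comparable weights. Summing \eqref{box} over the $j$-th tiling therefore yields
\begin{equation}\label{sum}
\Big\|1\wedge\frac{\Pi_jD}{\ell}\Big\|\leq C_1\Big\|1\wedge\frac{\Pi_j(w+r_j^2g^+)}{r_j^{1/2}\ell^\beta}\Big\|,\qquad \ell>0.
\end{equation}
The constant $C_1\geq1$ depends only on $\beta$. In particular it does not depend on $\Lambda$, and we now fix $\Lambda$ with $\Lambda^{\eta/2}\geq12C_1$.

\textbf{Step 3: Small scales.} Let $F_j=\|1\wedge(\Pi_jD/\ell_j)\|$ for $j\geq0$. By locating $D$ among the levels $\ell_i$, one checks that
\begin{equation}\label{levels}
D^\eta\leq\ell_j^{\eta-1}D+\Lambda\sum_{i\geq j}\ell_i^\eta\Big(1\wedge\frac D{\ell_i}\Big),\qquad j\in\mathbb Z.
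\end{equation}
For $\vartheta\leq1$ and $j\geq0$, the hypotheses and \eqref{rel} then give
\[
\frac{w+r_j^2g^+}{\ell_{j-1}}\leq\frac{3D+J}{\ell_{j-1}}+\vartheta\sum_{i\geq j}\Lambda^{-\eta(i-j)}\Big(1\wedge\frac D{\ell_i}\Big).
\]
Insert this in \eqref{sum} with $\ell=\ell_j$ and use \eqref{jensen}. For $j\geq1$ we get
\[
F_j\leq3C_1F_{j-1}+C_1\vartheta\sum_{i\geq j}\Lambda^{-\eta(i-j)}F_i+C\,(1\wedge\Lambda^j\bar J).
\]
The $F_j$ are bounded, so $S=\sum_{j\geq0}\Lambda^{-\eta j/2}F_j$ is finite. Summing the last inequality with these weights gives
\[
S\leq F_0+\tfrac14S+2C_1\vartheta S+C\bar J^{\eta/2}.
\]
Thus $S\leq2F_0+C\bar J^{\eta/2}$ as soon as $\vartheta\leq1/(8C_1)$.

\textbf{Step 4: The largest scale.} Let $I=\|w+r_0^2g^+\|$, which is finite. By \eqref{sum} with $j=0$ and \eqref{jensen},
\[
F_0\leq\frac{C_1I}{\ell_{-1}},\qquad\Big\|1\wedge\frac D{\ell_{-i}}\Big\|\leq\Lambda^{-\beta i}\,\frac{C_1I}{\ell_{-1}}\quad(i\geq1).
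\]
Let $j\to-\infty$ in \eqref{levels}. The terms with $i\geq0$ are controlled by $S$, and the remaining ones form a convergent series because $\eta<\beta$. Hence
\[
\|D^\eta\|\leq C_2\,\ell_0^{\eta-1}I+C\bar J^{\eta/2},
\]
where $C_2$ depends only on $\beta$ and $\eta$. Using the bound on $g$ and \eqref{rel} once more,
\[
I\leq2\|w\|+C_2\vartheta I+C\big(\bar J+\bar J^{\eta/2}\big).
\]
The middle term can be absorbed if $\vartheta\leq1/(2C_2)$. Finally, $\E w_t=\int_0^tP_{t-s}\E g_s\,ds$ and $P_s\omega\leq C\omega$ for $s\leq T$. Therefore
\[
\E\la w_t,\omega\ra\leq C\|g^+\|\leq Cr_0^{-2}I\leq C\int_0^t\E\la w_s,\omega\ra\,ds+C\big(\bar J+\bar J^{\eta/2}\big).
\]
The constants do not depend on $t\leq T$, and Gronwall's lemma completes the proof.
\end{proof}

We apply Lemma \ref{key} to the difference of two solutions. With a common noise, the difference would have too little noise wherever both solutions are positive. So we decorrelate the two noises by exactly the amount that the drift requires.

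\begin{proof}[Proof of Theorem \ref{T1}]
Weak existence was noted after Lemma \ref{ext}. Since $4\beta-3<\beta$, we may decrease $\eta$ so that $\eta<\beta$. The assumptions on $b$ give a constant $K\geq1$ with
\begin{equation}\label{bb}
|b(z)|\leq K(1+z),\qquad|b(z)-b(z')|\leq K(z^\eta+z-z'),\qquad0\leq z'\leq z.
\end{equation}

\textbf{Approximating equations:} For $n>K$, the Lipschitz functions
\[
\tilde b_n(z)=\sup_{z'\geq0}\big(b(z')-n|z-z'|\big)
\]
decrease to $b$ and are at most $K(1+z)$. Let $\chi$ be a smooth cutoff with $\mathbf 1_{[-1,1]}\leq\chi\leq\mathbf 1_{[-2,2]}$. Put $\chi_n(x,z)=\chi(x/n)\chi(z/n)$ and
\[
b_n(x,z)=\chi_n\,\tilde b_n(z)+(1-\chi_n)K(1+z).
\]
Then $b\leq b_n\leq K(1+z)$, and $b_n\to b$ locally uniformly.

Let $H=z^{-\beta}(b_n(x,z)-b_n(x,0)-Kz)$, with $H=0$ at $z=0$. This function is bounded and vanishes for $|x|>2n$. Girsanov's theorem therefore changes the drift $b_n$ into $b_n(x,0)+Kz$ on any bounded time interval. The density is a functional of the solution, since it involves the noise only where the solution is positive. By Corollary \ref{law}, the equation with drift $b_n$ has a unique law.

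\textbf{The coupling:} For real $v,w\geq0$ and $u=v+w$, define
\[
D=\min\big(u,\ w+|b(u)-b(v)|^{1/\eta}\big).
\]
Then $D$ is continuous, $w\leq D\leq u$, and $D=0$ when $w=0$. By \eqref{bb},
\begin{equation}\label{bD}
|b(u)-b(v)|\leq K(D^\eta+w).
\end{equation}
Since $\max(v^\beta,D^\beta)\leq u^\beta\leq v^\beta+D^\beta$, these three numbers are the sides of a possibly degenerate triangle. So there are $A_1$ and $A_2\geq0$ with
\begin{equation}\label{triangle}
A_1^2+A_2^2=D^{2\beta},\qquad(v^\beta+A_1)^2+A_2^2=u^{2\beta}.
\end{equation}
Explicitly, $A_1=(u^{2\beta}-D^{2\beta}-v^{2\beta})/(2v^\beta)$ for $v>0$, and $A_1=0$ for $v=0$. Both $A_1$ and $A_2$ are continuous, because
\[
0\leq u^{2\beta}-D^{2\beta}\leq u^{2\beta}-w^{2\beta}\leq2u^{2\beta-1}v.
\]

Now let $v$ be any solution of \eqref{spde}. Apply Lemma \ref{ext} with these $A_1,A_2$, with $w_0=0$, and with $f=b_n(x,v+w)-b(v)$. Call the resulting field $w^n$. By \eqref{triangle}, $u^n=v+w^n$ is a weak solution of the equation with drift $b_n$. Its law therefore does not depend on the choice of $v$.

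By \eqref{bD} and \eqref{triangle}, $w^n$ satisfies the assumptions of Lemma \ref{key} for a suitable white noise, with $\theta=\kappa=K$ and $J=b_n(x,u^n)-b(u^n)$. The moment bound \eqref{mom} is uniform in $n$, so $\bar J\to0$. Hence $\la w^n_t,\phi\ra\to0$ in $L^1$ for all $t$ and all $\phi\in C_c^\infty$. The finite-dimensional distributions of $v$ are thus the limits of those of $u^n$. This proves uniqueness in law.

\textbf{Pathwise uniqueness:} Let $\beta>3/4$. We use the classical passage from comparison and uniqueness in law to pathwise uniqueness; compare \cite{LG}. By Corollary \ref{comp}, the strong solutions with drifts $\tilde b_n$ decrease in $n$ and dominate every solution $v$ driven by the same noise. By tightness, their limit is a strong solution $\bar u$ of \eqref{spde}. Since $v\leq\bar u$ and the two have the same law, they coincide.
\end{proof}

\section{Solutions in $\cS$ and the Proof of Theorem \ref{T2}}

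From now on $\beta>3/4$ and $b(z)=\theta z^\eta$. Write
\[
b(z)=\int_0^\infty(1-e^{-\lambda z})\,\nu(d\lambda),\qquad\nu(d\lambda)=\frac{\theta\eta}{\Gamma(1-\eta)}\lambda^{-1-\eta}d\lambda.
\]
For real $n>0$ and $\delta\in[0,1]$, put
\[
a_n=\nu(n,\infty)=\frac{\theta n^{-\eta}}{\Gamma(1-\eta)},\qquad b^{n,\delta}(z)=\delta a_n+\int_0^n(1-e^{-\lambda z})\,\nu(d\lambda).
\]
These drifts are of the form \eqref{B}, with Lipschitz constant $L_n=Cn^{1-\eta}$. They satisfy $|b^{n,\delta}-b|\leq a_n$, and $b^{n,0}\uparrow b$ and $b^{n,1}\downarrow b$ as $n\to\infty$.

Let $u^{n,\delta}$ be the strong solution with drift $b^{n,\delta}$. By Corollary \ref{comp} and tightness,
\[
\underline u=\lim_{n}u^{n,0}\qquad\text{and}\qquad\bar u=\lim_{n}u^{n,1}
\]
are strong solutions of \eqref{power}, and every solution lies between them. We write $V^{n,\delta}$ and $V$ for $u^{n,\delta}$ and $\bar u$ when $u_0\equiv0$. These fields are stationary in $x$, and $\bar u\geq V$ for every $u_0$. Some solution leaves zero if and only if $V\not\equiv0$.

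\begin{lemma}\label{S}
Let $u$ be a solution of \eqref{power}.
\begin{itemize}
\item[i)] If $V\equiv0$, then $u=\bar u$.
\item[ii)] If $u\in\cS$, then $u=\bar u$. Moreover, for all $\delta\in(0,1]$, $T>0$ and $x\in\R$,
\[
\lim_{n\to\infty}\int_0^T\big|\E e^{-u(t,x)}-\E e^{-u^{n,\delta}(t,x)}\big|\,dt=0.
\]
\end{itemize}
\end{lemma}

\begin{proof}
Let $h(t,\lambda)=\sup_x\E e^{-\lambda u(t,x)}$. For deterministic $y\geq0$, Jensen's inequality gives $\E e^{-\la u_t,y\ra}\leq h(t,\la y,1\ra)$. Apply Lemma \ref{dual} with $B=b^{n,\delta}$ to both $u$ and $u^{n,\delta}$. This yields
\begin{equation}\label{diff}
\big|\E e^{-\la u_t,\phi\ra}-\E e^{-\la u_t^{n,\delta},\phi\ra}\big|\leq\liminf_{k\to\infty}\E\int_0^ta_nm_s\cE_s\,h(t-s,m_s)\,ds.
\end{equation}
Observe that $\int_0^ta_nm_s\cE_s\,ds=(1-\cE_t)/\delta$.

i) Take $\delta=1$ and use $h\leq1$. By Lemma \ref{dual} applied to $V^{n,1}$, the right-hand side of \eqref{diff} is at most $1-\E e^{-\la V_t^{n,1},\phi\ra}$. This tends to zero as $n\to\infty$. So $u_t$ and $\bar u_t$ have the same Laplace functional, and $u\leq\bar u$ forces equality.

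ii) For any $K>0$ we have $m\,h(t,m)\leq K+m\,h(t,K)$. By Fatou's lemma, the integral of the left-hand side of \eqref{diff} over $t\in[0,T]$ is at most
\[
a_nKT^2+\delta^{-1}\int_0^Th(t,K)\,dt.
\]
This bound does not depend on $\phi$, so we may let $\phi$ tend to the unit mass at $x$. Now let $n\to\infty$ and then $K\to\infty$. The last integral tends to zero because $u\in\cS$. This proves the stated limit, and its case $\delta=1$ gives $u=\bar u$.
\end{proof}

When $\eta<4\beta-3$, the drift dominates at small levels. We exploit this by a block argument in the style of Mueller and Tribe \cite{MT}. Let $f(x)=(1-|x|)^+$, and choose $A$ so that
\[
A\,P_sf(x)\geq4^{1/(1-\eta)}+1\quad\text{on }[1,4]\times[-2,2].
\]
For the rest of this section put
\[
r_j=2^{-j},\qquad\ell_j=(\theta r_j^2/A)^{1/(1-\eta)}.
\]
Call a point $(s,y)$ {\it $j$-good} if $u(s,\cdot)\geq\ell_j$ on $[y-r_j,y+r_j]$.

\begin{lemma}\label{step}
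Let $\eta<4\beta-3$ and let $u$ solve \eqref{power}. Conditionally on a fixed point $(s,y)$ being $j$-good,
\[
u\geq\ell_{j-1}\quad\text{on}\quad[s+r_j^2,s+4r_j^2]\times[y-2r_j,y+2r_j]
\]
with probability at least $1-Cr_j^5$. The constant depends only on $\beta,\eta,\theta$.
\end{lemma}

\begin{proof}
We have $b(z)\geq\theta\ell_j^{\eta-1}(z\wedge\ell_j)$. By Corollary \ref{comp} and \eqref{scaling}, the field $\ell_j^{-1}u(s+r_j^2t,y+r_jx)$ dominates the solution of
\[
\partial_tw=\tfrac12\partial_x^2w+A(w\wedge1)+\eps w^\beta\dot W,\qquad w_0=f,
\]
where $\eps^4=(A/\theta)\ell_j^{4\beta-3-\eta}$. Thus $\eps$ is a constant times a positive power of $r_j$, and we may assume $\eps\leq1$.

The solution $w^0$ without noise satisfies $w^0_t\geq P_tf$. Its mild form then gives $w_t^0\geq At\,P_tf$. So $w^0\geq\ell_{j-1}/\ell_j+1$ on $[1,4]\times[-2,2]$. Since the drift is Lipschitz, the Burkholder, Gronwall and Kolmogorov estimates give
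\[
\E\sup_{[1,4]\times[-2,2]}|w-w^0|^p\leq C_p\eps^p.
\]
Markov's inequality with $p$ large proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Let $u$ be a solution with $\inf\{t:u_t\not\equiv0\}=0$ a.s. Say that the $j$-step from a point {\it fails} if the point is $j$-good but the conclusion of Lemma \ref{step} does not hold.

\textbf{Positivity:} Fix $(s,y)$ and $T$. Consider the $O(r_j^{-4})$ points $(s+ir_j^2,y+lr_j)$ with integers $|l|\leq i\leq Tr_j^{-2}$. By Lemma \ref{step} and the Borel--Cantelli lemma, almost surely no $j$-step from these points fails once $j$ is large.

On the event $\{u(s,y)>0\}$, the point $(s,y)$ is $j$-good for all large $j$. By induction on $i$, so are all the above points. Hence
\[
u(t,x)>0\quad\text{whenever}\quad r_j^2\leq t-s\leq T,\quad|x-y|\leq(t-s)/r_j.
\]
Let $j\to\infty$, and let $s,y,T$ range over the rationals. We conclude that $u>0$ on $(0,\infty)\times\R$.

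\textbf{Membership in $\cS$:} Fix $(t,x)$ and $j$ with $r_j^2\leq t$, and put $t_i=t-\sum_{j<l\leq i}r_l^2$ for $i\geq j$. By positivity and continuity, $(t_i,x)$ is $i$-good for all large $i$. If $(t_i,x)$ is $i$-good and its $i$-step does not fail, then $(t_{i-1},x)$ is $(i-1)$-good. Therefore
\begin{equation}\label{lower}
\P(u(t,x)<\ell_j)\leq C\sum_{i>j}r_i^5.
\end{equation}
This holds uniformly in $x$ and $u_0$. So $u\in\cS$, and $u=\bar u$ by Lemma \ref{S}.

\textbf{Existence:} If $u_0\not\equiv0$, then $\bar u$ is a solution of the required kind. If $u_0\equiv0$, take a weak limit point of solutions started from the constants $1/k$. It is a solution started from zero and satisfies \eqref{lower}. Hence it belongs to $\cS$, and by Lemma \ref{S} it is the strong solution $V$.
\end{proof}

\section{Self-Similar Solutions and the Proof of Theorem \ref{T3}}

Let now $\eta=4\beta-3$. We have $\ell^{-\eta}b^{n,\delta}(\ell z)=b^{n\ell,\delta}(z)$. So the rescaling \eqref{scaling} with $r^2=\ell^{1-\eta}$ only replaces $n$ by $n\ell$. Letting $n\to\infty$, we see that $V$ is self-similar:
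\begin{equation}\label{ss}
\big(\ell^{-1}V(\ell^{1-\eta}t,\ell^{(1-\eta)/2}x)\big)_{t,x}\overset{d}{=}V,\qquad\ell>0.
\end{equation}
Write $U_\ell^{n,\delta}(t)=u^{n,\delta}(t,0)$ when $u_0\equiv\ell$. The same rescaling gives
\begin{equation}\label{ssU}
U_\ell^{n,\delta}(\ell^{1-\eta}t)\overset{d}{=}\ell\,U_1^{n\ell,\delta}(t).
\end{equation}

\begin{lemma}\label{01}
If $V\not\equiv0$, then $V\in\cS$.
\end{lemma}

\begin{proof}
By \eqref{ss} and stationarity, $p=\P(V(t,x)>0)$ is positive and does not depend on $t>0$ or $x$. For $s<t$, Corollary \ref{comp} shows that $V(t,x)$ dominates a copy of $V(t-s,x)$ built from the noise after time $s$. Thus $\P(V(t,x)>0\mid\cF_s)\geq p$.

By continuity, $V(t,x)$ is $\cF_{t-}$-measurable. Letting $s\uparrow t$ gives $\mathbf 1_{\{V(t,x)>0\}}\geq p$ a.s., so $p=1$. The uniformity in $x$ follows from stationarity.
\end{proof}

The next proof compares $V$ with a multiplicative random walk, which plays the part of the Lamperti process. As in \cite{BDMZ}, the power $1-\eta$ then produces a constant drift.

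\begin{lemma}\label{suff}
Condition \eqref{cramer} implies $V\not\equiv0$.
\end{lemma}

\begin{proof}
\textbf{Step 1: Flattening.} Fix $n$, and for $\ell\geq0$ set
\[
\Phi(\ell,t)=1-\E e^{-U_\ell^{n,1}(t)},\qquad\Psi_n(\ell)=\int_0^\infty e^{-t}\Phi(\ell,t)\,dt.
\]
Both are non-decreasing in $\ell$. If $f$ is a stationary non-negative field and $y\geq0$ is deterministic, Jensen's inequality gives
\[
\E e^{-\la f,y\ra}\leq\E e^{-f(0)\la y,1\ra}.
\]
By Lemma \ref{dual}, replacing an admissible stationary initial condition $f$ by the random constant $f(0)$ can therefore only increase $\E e^{-\la u_t^{n,1},\phi\ra}$. Apply this at time $s$ to the solution started from $\ell$, and let $\phi$ tend to the unit mass at $0$. We get $\Phi(\ell,s+t)\geq\E\Phi(U_\ell^{n,1}(s),t)$. Hence
\begin{equation}\label{flat}
\Psi_n(\ell)\geq e^{-s}\,\E\Psi_n\big(U_\ell^{n,1}(s)\big),\qquad\ell,s\geq0.
\end{equation}

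\textbf{Step 2: Two kinds of steps.} By \eqref{cramer} and monotone convergence, there are $n_0$ and $M\geq1$ with $\E(U_1^{n_0,0}(T)\wedge M)^{1-\eta}>1$. Multiply $U_1^{n_0,0}(T)\wedge M$ by an independent Bernoulli variable with mean close to $1$. This gives a variable $\xi\in[0,M]$ with
\[
\P(\xi=0)>0,\qquad\E\xi^{1-\eta}=1+\gamma T,\qquad\gamma>0.
\]
Neither $M$ nor $\gamma$ depends on $n$. Since $b^{n_0/\ell,0}\leq b^{n,1}$, comparison together with \eqref{ssU} and \eqref{flat} gives
\begin{equation}\label{s1}
\Psi_n(\ell)\geq e^{-T\ell^{1-\eta}}\,\E\Psi_n(\ell\xi),\qquad\ell>0.
\end{equation}

For the step from zero, write $U(s)=U_0^{n,1}(s)$. Then $\E U(s)\geq a_ns$, while $\E U(s)^8\leq Cs^2$ by \eqref{mom}. For every $\eps\in(0,1)$ it follows that
\[
\E(U(s)\wedge1)^{1-\eta}\geq\eps^{-\eta}\,\E[U(s);U(s)\leq\eps]\geq\eps^{-\eta}\big(a_ns-C\eps^{-7}s^2\big).
\]
So we can choose $s>0$ such that $\zeta=U(s)\wedge1$ satisfies $\E\zeta^{1-\eta}\geq\gamma s$. By \eqref{flat},
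\begin{equation}\label{s2}
\Psi_n(0)\geq e^{-s}\,\E\Psi_n(\zeta).
\end{equation}

\textbf{Step 3: The walk.} Define a Markov chain $(X_i)$ with $X_0=0$, using independent copies of $\xi$ and $\zeta$. From $\ell>0$ it moves to $\ell\xi$, and this step has duration $T\ell^{1-\eta}$. From $0$ it moves to $\zeta$, and this step has duration $s$. Let $\sigma_i$ be the total duration of the first $i$ steps, and let $N=\inf\{i:X_i\geq1\}$.

The process $X_i^{1-\eta}-\gamma\sigma_i$ is a submartingale, and $X_{i\wedge N}\leq M$. Therefore $\E\sigma_N\leq M/\gamma$. On $\{N=\infty\}$ the chain visits zero infinitely often, so $\sigma_N=\infty$ there. Hence $N<\infty$ a.s.

By \eqref{s1} and \eqref{s2}, $e^{-\sigma_i}\Psi_n(X_i)$ is a bounded supermartingale. Thus
\[
\Psi_n(0)\geq\E[e^{-\sigma_N}]\,\Psi_n(1)\geq e^{-M/\gamma}\int_0^\infty e^{-t}\big(1-\E e^{-\underline u(t,0)}\big)\,dt,
\]
where $\underline u$ starts from $1$. The right-hand side is positive and does not depend on $n$. Letting $n\to\infty$ shows that $V\not\equiv0$.
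\end{proof}

\begin{lemma}\label{nec}
If $V\not\equiv0$, then \eqref{cramer} holds.
\end{lemma}

\begin{proof}
Suppose that $V\not\equiv0$ and that \eqref{cramer} fails. By \eqref{ssU},
\begin{equation}\label{fail}
\E\,U_\ell^{n,0}(s)^{1-\eta}\leq\ell^{1-\eta}\qquad\text{for all }n,\ell>0,\ s\geq0.
\end{equation}
Fix $n\geq1$, $\delta\in(0,1]$ and $t\leq1$. Put $N=\lceil n^{1-\eta}\rceil$ and $s_i=it/N$, and consider the dual process for $B=b^{n,\delta}$. Since $e^{-L_ns}m_s$ is a supermartingale and $L_n\leq CN$,
\[
\E\Big[\delta a_n\int_{s_i}^{s_{i+1}}m_s\,ds\ \Big|\ Y_{s_i}\Big]\leq\ell\,m_{s_i},\qquad\text{where }\ell=C'\delta/n.
\]
The constant $C'$ depends only on $\theta$ and $\eta$. The function $1-e^{-z}$ is subadditive and concave, so
\[
1-\E\cE_t\leq\sum_{i<N}\big(1-\E e^{-\ell m_{s_i}}\big).
\]

The dual process for $b^{n,0}$ is the same as that for $b^{n,\delta}$. Lemma \ref{dual} therefore identifies the limits of both sides as $k\to\infty$. We then let $\phi$ tend to the unit mass at $0$, and use $1-e^{-z}\leq z^{1-\eta}$ and \eqref{fail}. This gives
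\[
1-\E e^{-V^{n,\delta}(t,0)}\leq\sum_{i<N}\big(1-\E e^{-U_\ell^{n,0}(s_i)}\big)\leq N\ell^{1-\eta}\leq C\delta^{1-\eta},
\]
with $C$ independent of $n$, $\delta$ and $t$. By Lemma \ref{01} we have $V\in\cS$. So Lemma \ref{S} ii) allows us to let $n\to\infty$:
\[
\int_0^1\big(1-\E e^{-V(t,0)}\big)\,dt\leq C\delta^{1-\eta}.
\]
Since $\delta$ is arbitrary, this contradicts $V\in\cS$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Let $\Theta$ be the set of $\theta>0$ for which $V\not\equiv0$. By Lemmas \ref{suff} and \ref{nec}, it is also the set on which \eqref{cramer} holds. It has the following four properties.
\begin{itemize}
\item[-] If $\theta\in\Theta$ and $\theta'>\theta$, then $\theta'\in\Theta$, by Corollary \ref{comp}.
\item[-] $\Theta$ does not meet $(0,\theta_*)$. To see this, apply Lemma \ref{key} with $w=D=V$ and $J=0$, noting that $4\beta-3<\beta$.
\item[-] $\Theta$ contains all large $\theta$. Indeed, $u^{1,0}(t/\theta,x/\sqrt\theta)$ solves the equation for $\theta=1$ with the noise multiplied by $\theta^{-1/4}$. So, as $\theta\to\infty$, $U_1^{1,0}(1/\theta)$ converges in law to the value at time $1$ of the solution without noise. This value exceeds $1$, and \eqref{cramer} follows from Fatou's lemma.
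\item[-] $\Theta$ is open. Indeed, \eqref{cramer} holds if and only if $\E(U_1^{n,0}(T)\wedge M)^{1-\eta}>1$ for some $n,M,T$. Each such expectation is continuous in $\theta$, by tightness and Corollary \ref{law}.
\end{itemize}
Hence $\Theta=(\theta_c,\infty)$ for some $\theta_c\in(0,\infty)$.

A) If $\theta>\theta_c$, then $V\in\cS$ by Lemma \ref{01}. Since $\bar u\geq V$, the strong solution $\bar u$ belongs to $\cS$ for every $u_0$. By Lemma \ref{S} ii), it is the only solution in $\cS$. For $u_0\equiv0$ it is self-similar by \eqref{ss}, and it differs from the zero solution.

B) If $\theta\leq\theta_c$, then $V\equiv0$. By Lemma \ref{S} i), every solution equals $\bar u$.
\end{proof}

\end{document}
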